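\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corolletter}[thmletter]{Corollary}

\newcommand{\p}[1]{\par\medskip\noindent{\bf #1.}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathtt F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Higman embeddings and algebraic hyperbolicity]{A Higman embedding theorem for algebraically hyperbolic groups}
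\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the finitely generated subgroups of algebraically hyperbolic groups with finite classifying spaces: they are the recursively presented algebraically hyperbolic groups of finite cohomological dimension. The analogous statements hold for weakly algebraically hyperbolic groups and for groups with no Baumslag--Solitar subgroups. All three follow from a malnormal embedding theorem which replaces a recursive classifying space by a finite one of the same dimension, and creates no new non-cyclic centralisers.

We deduce that the three classes are distinct among groups with finite $3$-dimensional classifying spaces, contrary to an expectation of Gardam, Kielak and Logan. We also obtain an algebraically hyperbolic group with a finite $2$-dimensional classifying space which contains $\mathbb Q$ and has unsolvable word problem.
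\end{abstract}

\maketitle

\section{Introduction}

A torsion-free hyperbolic group is of \emph{type $\F$}, meaning that it has a finite classifying space. It is also \emph{$\BS$-free}, meaning that none of the groups $\BS(m,n)=\langle a,t\mid t^{-1}a^mt=a^n\rangle$ with $mn\neq0$ embeds in it. Gromov asked whether these two properties characterise hyperbolicity \cite{Bestvina}. Following Brady's finitely presented example \cite{Brady}, Italiano, Martelli and Migliorini showed that they do not \cite{IMM}, although they do for one-relator groups \cite{OAI1}. The groups in \cite{Brady,IMM} are subgroups of hyperbolic groups, so they leave open the possibility that the two properties force much of the algebraic structure of a hyperbolic group.

Gardam, Kielak and Logan \cite{GKL} set up a framework for this problem. A torsion-free group is \emph{algebraically hyperbolic (AH)} if its non-trivial elements have abelian centralisers and it has no subgroup $L\rtimes\Z$ with $L$ non-trivial and locally cyclic. A group is \emph{weakly AH} if it has no $\Z^2$ subgroup and no element $x\neq1$ has conjugate powers $x^m,x^n$ with $|m|\neq|n|$. They prove that
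\[
\text{AH}\subsetneq\text{weakly AH}\subsetneq\text{$\BS$-free},
\]
and that the classes agree in cohomological dimension $2$. They ask whether a $\BS$-free or weakly AH group with a finite classifying space of dimension at most $3$ must be hyperbolic. They also suspect that the groups which separate the first two classes cannot occur inside weakly AH groups of type $\F$. Behind all of this lies the following question.

\begin{question}\label{qn:main}
Which groups are subgroups of AH, weakly AH, or $\BS$-free groups of type $\F$?
\end{question}

We show that the obvious restrictions are the only ones.

\p{The embedding theorem}
A simplicial complex is \emph{recursive} if its vertices are natural numbers and its set of simplices is recursively enumerable. A subgroup $G\le H$ is \emph{malnormal} if $G\cap G^h=1$ whenever $h\in H\smallsetminus G$.

\begin{thmletter}[Theorem \ref{thm:embedding} and Lemma \ref{lem:telescope}]\label{thm:A}
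Every countable recursively presented group $G$ of finite cohomological dimension embeds in a group $H$ of type $\F$ in such a way that
\begin{enumerate}
\item $G$ is malnormal in $H$, and
\item every element of $H$ which is not conjugate into $G$ lies in a malnormal infinite cyclic subgroup of $H$.
\end{enumerate}
If $G$ has a recursive classifying space of dimension at most $d$, where $d\ge2$, then $H$ can be chosen to have a finite classifying space of dimension at most $d$.
\end{thmletter}

Every Baumslag--Solitar subgroup of $H$, and every non-cyclic centraliser of a non-trivial element, is therefore conjugate into $G$. This answers Question \ref{qn:main} for finitely generated groups.

\begin{thmletter}[Theorem \ref{thm:subgroups}]\label{thm:B}
Let $\mathcal P$ be one of the properties AH, weakly AH and $\BS$-free. A finitely generated group embeds in a group of type $\F$ with $\mathcal P$ if and only if it has $\mathcal P$, is recursively presented, and has finite cohomological dimension.
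\end{thmletter}

\p{Low dimensions}
The control on dimension lets us separate the three classes in the first dimension where this is possible.

\begin{corolletter}[Corollary \ref{cor:separate}]\label{cor:C}
Among groups with finite $3$-dimensional classifying spaces, there is a weakly AH group which is not AH, and there is a $\BS$-free group which is not weakly AH.
\end{corolletter}

The first group contains a torsion-free central extension of an infinite Burnside group. This extension has cohomological dimension $3$, which answers \cite[Question 1.4]{GKL}. In dimension $2$ the classes coincide, but their members can be very far from hyperbolic.

\begin{corolletter}[Corollary \ref{cor:wild}]\label{cor:D}
There is an AH group with a finite $2$-dimensional classifying space which has unsolvable word problem and contains both $\mathbb Q$ and a torsion-free Tarski monster.
\end{corolletter}

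In particular, \cite[Questions 1.1 and 1.2]{GKL} have negative answers.

\p{Earlier embedding theorems}
Higman embedded every recursively presented group in a finitely presented one \cite{Higman}. The closest predecessor of Theorem \ref{thm:A} is Sapir's theorem that a finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation \cite{Sapir}. This is the case $d=2$ without (1) and (2). Wagner obtained malnormal embeddings in finitely presented groups \cite{Wagner}. Higher finiteness properties were considered by Fournier-Facio and Zaremsky \cite{FZ}, and embeddings in groups of type $\F_n$ and $\F_\infty$ were recently constructed in \cite{BM} and \cite{OAI2} respectively. None of these results excludes new $\Z^2$ subgroups, and we use none of them.

\p{The method}
We build finite $d$-complexes $Z_n$, for all large $n$, so that $Z_n$ is obtained from a finely subdivided model of $Z_{n+1}$ by identifying small pieces with one another. The identifications are negatively curved, so they change neither asphericity nor centralisers. They also reduce the number of cells so much that $Z_n$ has room to describe $Z_{n+1}$. A diagonal argument then produces the whole sequence at once. We plant the $n$th piece of a classifying space for $G$ in $Z_n$, and $G$ turns out to be the intersection of the groups $\pi_1(Z_n)$.

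The use of self-reference is modelled on the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}. The identifications are a variant of Davis's reflection trick \cite{Davis} and of relative hyperbolisation \cite{DJW}. They rely on the simplicial non-positive curvature of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}, and are close in spirit to their developments of billiards \cite{JSb}.

\p{Outline of the paper}
In Section \ref{sec:folding} we introduce the identifications, which we call folds. In Section \ref{sec:digit} we show that they can compress a set of $2^b$ elements to one of $2^{\eps b}$ elements. In Section \ref{sec:tests} we apply this to complexes defined by local tests, and in Section \ref{sec:self} we carry out the diagonal argument. Theorem \ref{thm:A} is proved in Section \ref{sec:embedding}, and its consequences in Section \ref{sec:applications}.

\section{Folding}\label{sec:folding}

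In this section we define folds and prove that they preserve asphericity and centralisers.

Fix $d\ge2$ and write $[d]=\{0,\dots,d\}$. A \emph{coloured complex} is a $\Delta$-complex whose vertices have colours in $[d]$, with the vertices of each simplex having distinct colours. The set of these colours is the \emph{type} of the simplex. If $Y$ is a regular cell complex of dimension at most $d$, then its barycentric subdivision $\sd Y$ is a flag simplicial complex, which we colour by dimension. The \emph{carrier} of a point, or of a simplex of a subdivision, is the smallest closed cell containing it.

\subsection{Folds}
We need the following complexes.

\begin{theorem}[Januszkiewicz--\'Swi\k{a}tkowski]\label{thm:JS}
For every $k\ge2$ there is a non-empty finite coloured flag simplicial complex $\Lambda$, with no induced cycle of length $4$, in which every simplex lies in a $d$-simplex and every $(d-1)$-simplex lies in exactly $k$ of them.
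\end{theorem}

Indeed, \cite[Section 19]{JS} provides in every dimension a $6$-systolic simplex of finite groups with trivial group on the top face and prescribed finite groups on the faces of codimension one. Take the dimension to be $d+1$ and the prescribed groups to have order $k$, and let $\Lambda$ be the link of a vertex in its local development.

Let $\Omega$ be the set of $d$-simplices of such a complex $\Lambda$. For $I\subseteq[d]$ and $\lambda,\lambda'\in\Omega$, write $\lambda\sim_I\lambda'$ if $\lambda$ and $\lambda'$ have the same vertex of colour $i$ for every $i\notin I$.

\begin{definition}
Let $Y$ be a coloured flag simplicial complex, let $O$ be a set of vertices, and let $P_O$ be the poset of simplices with a vertex in $O$. Suppose that $P_O$ is identified with a disjoint union $\Omega\times R$ of copies of a poset $R$, and that the type of $(\lambda,\rho)$ depends only on $\rho$. Let $I(\rho)$ be the set of colours of those vertices of $(\lambda,\rho)$ which lie in $O$. The associated \emph{fold} is the map from $Y$ to the coloured complex $Y'$ obtained from $\sd Y$ by identifying the simplices
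\[
(\lambda,\rho_0)<\dots<(\lambda,\rho_k)\qquad\text{and}\qquad(\lambda',\rho_0)<\dots<(\lambda',\rho_k)
\]
whenever $\lambda\sim_{I(\rho_0)}\lambda'$. A \emph{folding} is a finite composition of folds and barycentric subdivisions.
\end{definition}

The set $I(\rho)$ does not depend on $\lambda$, because $O$ is the set of minimal elements of $P_O$. It grows with $\rho$, so the identifications are compatible with taking faces.

\subsection{The effect on universal covers}
Let $Y\to Y'$ be a folding, where $Y$ is a subcomplex of a finite CW complex $Z$, and form the pushout $Z'=Z\cup_YY'$. None of these spaces need be connected. Let $E$ be the universal cover of a component of $Z'$, with deck group $\Gamma$. The components of the pullback $E\times_{Z'}Z$ are called \emph{sheets}. They are permuted by $\Gamma$, and each of them maps to $E$. Write $\widehat E\subseteq E$ for the preimage of $Y'$, and $\widehat S$ for the preimage of $Y$ in a sheet $S$.

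\begin{proposition}\label{prop:folding}
\leavevmode
\begin{enumerate}
\item Every sheet is simply connected, and $\bigoplus_SH_k(S)\to H_k(E)$ is an isomorphism for $k\ge2$.
\item For every sheet $S$ there is a $\Stab(S)$-equivariant map $r_S\colon E\to S$ such that $S\to E\to S$ is the identity. It sends each closed vertex star of $\widehat E$ into a closed vertex star of $\widehat S$. For every other sheet $S_1$, the map $S_1\to E\to S$ is null-homotopic and has image in a closed vertex star of $\widehat S$.
\item A non-trivial element of $\Gamma$ stabilises at most one sheet. If $\Gamma$ is torsion-free, then an element which stabilises no sheet lies in a malnormal infinite cyclic subgroup.
\end{enumerate}
\end{proposition}

\begin{proof}
These statements pass to compositions: the sheets for the last step are universal covers to which the previous step applies, their stabilisers are malnormal, and malnormality is transitive. They are clear for a subdivision. So assume that $Y\to Y'$ is a single fold.

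\emph{A cube complex.}
The space $Z'$ is homotopy equivalent to the double mapping cylinder $Z\cup(Y\times[0,1])\cup Y'$. In the cover $\overline E\simeq E$ of this space the sheets are disjoint subcomplexes. Collapse each sheet $S$ to a point $c_S$ and call the result $W$. It is simply connected, and it is the union of $\widehat E$ with the cones on the maps $\widehat S\to\widehat E$. Away from the points $c_S$, the group $\Gamma$ acts by covering transformations.

The cone on $Y$ has a standard cubulation, with a cube $[\alpha,\tau]$ for each pair of possibly empty simplices $\alpha\subseteq\tau$. The vertices of this cube are the simplices between $\alpha$ and $\tau$. The cubes with $\alpha\neq\emptyset$ cubulate $Y$, and triangulating them by chains gives $\sd Y$. The fold identifies $[(\lambda,\rho),(\lambda,\rho')]$ with $[(\lambda',\rho),(\lambda',\rho')]$ when $\lambda\sim_{I(\rho)}\lambda'$. Hence $W$ is a finite-dimensional cube complex. The \emph{height} of a vertex is the cardinality of the corresponding simplex. It lies between $0$ and $d+1$, and vanishes exactly at the points $c_S$. Direct each edge towards its higher end. Opposite sides of a square then point the same way.

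\emph{Links.}
The link of $c_S$ is $\widehat S$. This covers a union of components of $Y$, so it is flag. At a vertex corresponding to $\sigma\notin P_O$ no corners are identified, and the link is the join of $\lk_Y(\sigma)$ with a simplex.

Now let $\sigma=(\lambda,\rho)$ and $I=I(\rho)$. Let $\Lambda_I$ be the link in $\Lambda$ of the face of $\lambda$ of type $[d]\smallsetminus I$, so that $\Lambda_{[d]}=\Lambda$. A corner at the image of $\sigma$ comes from a cube $[\alpha,(\lambda',\rho')]$ containing $(\lambda',\rho)$, where $\lambda'\sim_I\lambda$. It is specified by $\lambda'$, by $\rho'\ge\rho$, and by the set $I'$ of colours deleted from $(\lambda',\rho)$ to obtain $\alpha$. After the fold, only the $\sim_{I\smallsetminus I'}$-class of $\lambda'$ matters. Such a class is the same thing as a simplex of $\Lambda_I$ of type $I\cap I'$. The link is therefore
\[
\lk_Y(\sigma)*(\Lambda_I*\Delta),
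\]
where $\Delta$ is a possibly empty simplex. The factor in brackets corresponds to the edges pointing towards the vertex.

All links are thus flag, so $W$ is CAT(0) by Gromov's criterion \cite[Chapter II.5]{BH}. Moreover, at each vertex the incoming edges span a subcomplex of the link with no induced $4$-cycle.

\emph{Hyperbolicity.}
A CAT(0) cube complex is hyperbolic if there is a bound on $\min(p,q)$ over all combinatorial isometric embeddings $\psi$ of grids $[0,p]\times[0,q]$ into it; see \cite[Theorem 3.1]{Genevois}. Suppose that such a $\psi$ exists with $p,q>2(d+1)$. For these $p,q$, choose it to minimise the sum of the heights of the vertices.

The direction of the edge from $\psi(i,j)$ to $\psi(i+1,j)$ depends only on $i$. As $p>2(d+1)$, there is a column $i$ towards which the horizontal edges on both sides point. Similarly there is such a row $j$. The four edges at $\psi(i,j)$ are incoming and form a $4$-cycle in the link, so two opposite ones, say the horizontal ones, span a square. Their hyperplanes cross, and hence the two horizontal edges at $\psi(i,k)$ span a square for every $k$. Replace each $\psi(i,k)$ by the opposite corner of this square. This only changes the order in which the rows cross two hyperplanes, so the new map is again isometric. It has smaller total height, a contradiction. Thus $W$ is hyperbolic.

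\emph{Proof of (3).}
An element stabilising two sheets fixes the geodesic between their cone points, and so is trivial.

An element $h$ stabilising no sheet has no fixed point in $W$, so it has an axis \cite{Bridson}. The union of the lines parallel to this axis splits as the product of $\mathbb R$ with a complete CAT(0) space \cite[II.2.14]{BH}, which is bounded by hyperbolicity. Its circumcentre gives a line $\ell$ invariant under the group $L$ of all elements preserving the parallelism class. Most points of $\ell$ are not cone points, so $L$ acts faithfully and discretely on $\ell$. If $\Gamma$ is torsion-free, it follows that $L\cong\Z$. If $L\cap gLg^{-1}\neq1$, then $\ell$ and $g\ell$ are axes of a common element. They are then parallel, and $g\in L$.

\emph{Proof of (2).}
Let $V$ be the union of the cubes containing $c_S$. It is the cubical cone on $\widehat S$, and we identify $V\cap\widehat E$ with $\widehat S$. It is convex, because its vertices are those separated from $c_S$ only by hyperplanes adjacent to $c_S$. Let $\pi\colon W\to V$ be the combinatorial projection \cite[Section 2]{Genevois}. It sends an edge to a parallel edge if the dual hyperplane meets $V$, and collapses it otherwise. Hence it respects directions, and is simplicial for the triangulations by chains.

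All edges at $c_S$ lie in $V$, so no other vertex projects to $c_S$. Thus $\pi$ restricts to a simplicial retraction $\widehat E\to\sd\widehat S$, which sends closed vertex stars into closed vertex stars of $\widehat S$. If $S_1\neq S$, then $\pi(c_{S_1})$ is a non-empty simplex $\sigma$ of $\widehat S$. Every vertex of $\sd\widehat S_1$ is reached from $c_{S_1}$ by a directed path, so it is sent to a simplex containing $\sigma$. These simplices span a cone in $\sd\widehat S$, and this cone lies in a closed vertex star of $\widehat S$.

Now $E$ is obtained by attaching the sheets to $\widehat E$. Define $r_S$ to be $\pi$ on $\widehat E$ and the identity on $S$, and extend it over each other sheet with values in the cone just found. This can be done equivariantly, since $\Stab(S)$ permutes the other sheets freely.

\emph{Proof of (1).}
Each sheet is a retract of $E$, so it is simply connected. As $W$ is contractible, $H_k(\overline E,\bigsqcup S)\cong H_k(W,\{c_S\}_S)=0$ for $k\ge2$. The long exact sequence of the pair finishes the proof.
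\end{proof}

\section{Compressing a digit}\label{sec:digit}

In this section we fold $2^b$ copies of a simplex so that at most $2^{\eps b}$ remain distinct over each point, using at most $\eps b$ subdivisions.

\p{Presheaves and moves}
A \emph{presheaf} $F$ on a coloured simplicial complex $K$ consists of finite sets $F(\sigma)$, one for each simplex, with compatible restriction maps to faces. Its \emph{total space} is the coloured complex whose simplices are the pairs $(\sigma,v)$ with $v\in F(\sigma)$. We pull presheaves back to subdivisions using carriers, and this subdivides the total space. Open subsets of $K$ will always be unions of open simplices.

A \emph{move} on $F$ has two steps. First replace $K$ by its barycentric subdivision, so that the total space becomes flag. Next choose a set $O$ of vertices of the new $K$. The union of their open stars is the \emph{support} of the move. Over the support, choose a decomposition of presheaves $F=(\Omega\times F^0)\sqcup F^1$ with $\Omega$ constant. Then fold the total space at the vertices of the first summand which lie over $O$.

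The result is the total space of a presheaf on $\sd K$. Its value on $\sigma_0<\dots<\sigma_k$ is the quotient of $F(\sigma_k)$ by the relation $\sim_I$ on the factor $\Omega$, where $I$ is the set of colours of $O\cap\sigma_0$. So a move subdivides the base twice, replaces $F$ by a quotient, and changes no value outside its support. Moves can be pulled back along colour-preserving simplicial maps. A move on $F$ also defines a move on any presheaf which has $F$ as a direct factor over the support.

\p{The compression}
Let $\Theta$ be the join of $d+1$ copies of the set $\{\mathrm{on},\mathrm{off}\}$, one of each colour. Let $\Theta_{\rm on}$ be the closed simplex spanned by the on-vertices, and let $U\supseteq\Theta_{\rm on}$ be the union of their open stars.

\begin{proposition}\label{prop:digit}
For every $\eps>0$ there are a complex $\Lambda$, a power of two $b$, and an even number $N$ with $2\le N\le\eps b$, with the following property. A sequence of $N/2$ moves supported in $U$ turns the constant presheaf $\Sigma=\{0,1\}^b$ on $\Theta$ into a presheaf $Q$ on $\sd^N\Theta$ such that $|Q(\tau)|\le2^{\eps b}$ for all $\tau\subseteq\Theta_{\rm on}$.
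\end{proposition}

\begin{proof}
Set $\nu_0=0$ and $\nu_t=d+(d+1)\nu_{t-1}$. Choose a power of two $c\ge\max(1,2/\eps)$, and take $\Lambda$ from Theorem \ref{thm:JS} with $k=2^c$. Then choose powers of two $r$ and $l$, in this order, with
\[
\log_2(1+2|\Omega|)\le\eps cr/2\qquad\text{and}\qquad\nu_r\le\eps l/2 .
\]
Put $b=crl$ and $N=2rl\le\eps b$. Write $\Sigma$ as a product of $l$ constant presheaves $F_1,\dots,F_l$ of cardinality $2^{cr}$.

We perform $r$ rounds, each consisting of one move on each factor in turn. After round $t$ there will be open sets $U_{t,k}\subseteq U$ such that $F_k$ is constant on each component of $U_{t,k}$. Start with $U_{0,k}=U$. For the move on $F_k$ in round $t$, let $K$ be the base after the first step of the move, and let $O$ consist of all vertices of $K$ in $U_{t-1,k}$. On each component of $U_{t-1,k}$, write the value of $F_k$ as $(\Omega\times F^0)\sqcup F^1$ with $|F^1|<|\Omega|$. Let $U_{t,k}$ be the union of the open stars in $\sd K$ of the vertices in $O$.

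These stars are disjoint. On each of them the new $F_k$ is constant, and its cardinality has changed from some $s$ to at most $2^{-c}s+|\Omega|$. So at the end $F_k$ has cardinality at most $1+2|\Omega|$ on $U_{r,k}$.

We claim that each $y\in\Theta_{\rm on}$ lies outside $U_{t,k}$ for at most $\nu_t$ values of $k$. This holds for $t=0$. Suppose that $y\notin U_{t,k}$. With $K$ as above, let $\sigma_0<\dots<\sigma_j$ be the carrier of $y$ in $\sd K$.

If $\sigma_0$ is not a vertex, then $j<\dim\sigma_j$, so the dimension of the carrier of $y$ has dropped. Subdivision never raises this dimension, so this happens for at most $d$ values of $k$.

Otherwise $\sigma_0$ is a vertex outside $U_{t-1,k}$. It lies in the carrier $\tau\subseteq\Theta_{\rm on}$ of $y$ in the triangulation with which round $t$ began. The complement of $U_{t-1,k}$ is a subcomplex of that triangulation, so it contains a vertex of $\tau$. By induction this happens for at most $(d+1)\nu_{t-1}$ values of $k$. The claim follows.

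Over $\Theta_{\rm on}$ we therefore have $\log_2|Q|\le\nu_rcr+l\log_2(1+2|\Omega|)\le\eps b$.
\end{proof}

We regard the elements of any quotient of $\Sigma$ as subsets of $\Sigma$. Restriction maps then send a subset to a subset containing it.

\p{Symbols}
A \emph{symbol} is a quadruple $(\kappa,\tau,\kappa',v)$, where $\tau$ is a simplex of $\sd^N\Theta$, where $v\subseteq\Sigma$, and where $\kappa,\kappa'$ are partial functions from $[d]$ to the set of subsets of $[d]$. We order symbols entrywise, using extension of functions, the face relation, and reverse inclusion of subsets of $\Sigma$. A symbol is \emph{short} if $v=\Sigma$, or if $\tau\subseteq\Theta_{\rm on}$ and $v\in Q(\tau)$.

Since $2\le N\le\eps b$, there are $2^{O(\eps b)}$ short symbols, where the implied constant depends only on $d$. We now fix $\eps$ so small that the short symbols, together with one dummy value, can be encoded using at most
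\begin{equation}\label{eq:bits}
\frac{b}{4(d+1)}
\end{equation}
bits each. From now on $\Lambda$, $b$, $N$ and $Q$ are fixed.

\section{Complexes defined by local tests}\label{sec:tests}

In this section we replace a complex whose vertices are binary strings by a model in which most parts of the strings can be compressed at each point.

Let $m$ be a multiple of $b$. A \emph{test} has a non-empty type $I\subseteq[d]$. It reads certain fixed bits of a tuple $(x_i)_{i\in I}$ of strings in $\{0,1\}^m$, and the tuple passes or fails according to their values. Fix tests numbered $1,\dots,T$, of types $I_1,\dots,I_T$, each reading at most $w$ bits. They define a coloured simplicial complex $Y$, whose simplices of type $I$ are the tuples $(x_i)_{i\in I}$ which pass every test $u$ with $I_u\subseteq I$.

We divide each string into $m/b$ \emph{digits} in $\Sigma$. The $d+1$ strings have $M=(d+1)m/b$ digits in total, which we number consecutively. Simplicial complexes carry the path metric in which simplices are regular with side $1$. In this section cube complexes carry the $\ell^\infty$ path metric.

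\subsection{Separating the tests}
Let $\mathcal T_0$ be the rooted tree whose vertices are the words of at most $m/b$ digits. Form $\mathcal T$ by attaching a path of $T$ edges, called a \emph{tail}, at each complete string. Collapsing $\mathcal T_0$ turns $\mathcal T$ into a star with one leg for each string.

We identify $Y$ with its usual cubical model. This consists of the $(d+1)$-tuples of points of the star in which some coordinate is a leaf, and the legs containing the non-central coordinates form a simplex of $Y$. Barycentric coordinates are proportional to distances from the centre.

Let $J\subseteq\mathcal T^{d+1}$ be the $d$-dimensional cube complex of points with at least one coordinate a leaf. A point $y\in J$ determines a string $x_i$ for each $i$ with $y_i\notin\mathcal T_0$. Say that $y$ \emph{fails} test $u$ if it determines $x_i$ for all $i\in I_u$ and these strings fail $u$. Define subcomplexes $C^0\subseteq C\subseteq J$ as follows. The points of $C^0$ are those which fail no test. A point $y$ is excluded from $C$ if, for some $u$, it fails test $u$ and has a coordinate in the interior of the $u$th edge of a tail. Let $C^+$ be the union of the components of $C$ which meet $C^0$.

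\begin{lemma}\label{lem:model}
The components of $C\smallsetminus C^+$ are contractible. The map $C^0\to Y$ which collapses $\mathcal T_0$ in each coordinate extends to a homotopy equivalence $p\colon C^+\to Y$ with Lipschitz constant $O(1/T)$, where the implied constant depends only on $d$.
\end{lemma}

\begin{proof}
The preimage in $C^0$ of a closed cube of $Y$ is a product of trees, so $C^0\to Y$ is a homotopy equivalence. It is $O(1/T)$-Lipschitz, because tails have length $T$.

Let $J_k$ be the set of points of $J$ with at most $k$ coordinates in interiors of tails. Put $C_k=C^0\cup(C\cap J_k)$, so that $C_{-1}=C^0$ and $C_d=C$. The space $J_k$ is obtained from $J_{k-1}$ by adding products $\Pi$ in which $k$ factors are closed tails and each other factor is $\mathcal T_0$ or a leaf. All points of $\Pi\smallsetminus J_{k-1}$ fail the same set of tests. If this set is empty then $\Pi\subseteq C^0$.

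If it is not empty, delete from each tail factor the open edges numbered by these tests. This leaves a disjoint union of \emph{boxes}, each a product of trees and possibly degenerate intervals. No interval contains both ends of its tail. The boxes lie in $C$, since points of $\Pi\cap J_{k-1}$ fail no additional tests, and $C_k$ is the union of $C_{k-1}$ with all the boxes.

Consider the interval factors of a box which contain an end of their tail, and let $t_1,\dots,t_l$ be the distances to these ends. If $l=0$, then the box is a contractible component of $C_k$. Otherwise it meets $C_{k-1}$ in the set $\{\min t_i=0\}$, and it deformation retracts to this set by subtracting $\min t_i$ from each of $t_1,\dots,t_l$. The retraction is $2$-Lipschitz. Composing these retractions for $k=d,\dots,1$ proves the lemma.
\end{proof}

\subsection{Folding the digits}
Distance from the root maps $J$ onto the cube complex
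\[
D=\{y\in[0,m/b+T]^{d+1}:\max y_i=m/b+T\}.
\]
Put $K_0=\sd D$ and $K_j=\sd^NK_{j-1}$ for $1\le j\le M$. Write $e_u=[m/b+u-1,\,m/b+u]$.

If digit $j$ is the $k$th digit of $x_i$, say that it is \emph{present} at $y\in D$ when $y_i>k-1$. Test $u$ is \emph{active} at $y$ if some coordinate of $y$ lies in the interior of $e_u$ and $y_i>m/b$ for all $i\in I_u$. For a simplex, these terms refer to its interior points. Let $F_j$ be the presheaf on $K_0$ which equals $\Sigma$ where digit $j$ is present, and the one-point quotient of $\Sigma$ elsewhere. Then $\sd J$ is the total space of $\prod_jF_j$, and $\sd C$ is the total space of the subpresheaf of tuples which pass the active tests.

Let $U_j\subseteq D$ be the set of points at which digit $j$ is present, and which have no coordinate in $e_u$ for any test $u$ reading a bit of digit $j$. Its complement is a subcomplex of $D$, and so is a full subcomplex of each $K_i$. Let $\theta_j\colon K_{j-1}\to\Theta$ be the colour-preserving map which sends a vertex to an on-vertex exactly when it lies in $U_j$. By fullness, $\theta_j^{-1}(U)=U_j$.

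For $j=1,\dots,M$ in turn, pull back the moves of Proposition \ref{prop:digit} along $\theta_j$ and apply them to $F_j$. No test active in $U_j$ reads digit $j$. So $F_j$ is a direct factor of our subpresheaf over $U_j$, and these are moves on the subpresheaf. We obtain a folding
\[
\sd C\longrightarrow C' .
\]
A simplex of $C'$ is a tuple $(\sigma;v_1,\dots,v_M)$ as follows. The first entry is a simplex of $K_M$, whose carrier in $K_j$ we denote by $\sigma_j$. We have $v_j\in Q(\theta_j(\sigma_j))$ if digit $j$ is present, and $v_j=\Sigma$ otherwise. Finally, the active tests are passed. This makes sense because the $v_j$ which they read are singletons.

\subsection{Describing the result}
Let $\kappa_j$ send the colour of each vertex of $\sigma_j$ to the type of the carrier of that vertex in $K_0$. We call $\sigma_0$ the \emph{base} of the simplex. Its \emph{word} is the sequence of symbols
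\[
a_j=(\kappa_{j-1},\,\theta_j(\sigma_j),\,\kappa_j,\,v_j),\qquad 1\le j\le M.
\]

Given a simplex $\sigma_0$ of $K_0$, let $\mu_j$ be the set of colours of its vertices in $U_j$. Let $\mathcal A_j$ be the set of symbols $(\kappa,\tau,\kappa',v)$ such that:
\begin{itemize}
\item the carrier of $\tau$ in $\Theta$ has the domain of $\kappa$ as its type, and its vertex of colour $i$ is on exactly when $\kappa(i)$ meets $\mu_j$;
\item the domain of $\kappa'$ is the type of $\tau$, and $\kappa'$ sends the colour of a vertex of $\tau$ to the union of the sets $\kappa(i)$, for $i$ in the type of the carrier of that vertex in $\Theta$;
\item $v\in Q(\tau)$ if digit $j$ is present on $\sigma_0$, and $v=\Sigma$ otherwise.
\end{itemize}
Call $j$ \emph{exceptional} if digit $j$ is present on $\sigma_0$ but some vertex of $\sigma_0$ is outside $U_j$.

\begin{lemma}\label{lem:words}
A simplex of $C'$ is determined by its base and word, and the face relation is the entrywise order on $(\sigma_0;a_1,\dots,a_M)$. The words with base $\sigma_0$ are those for which
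\begin{enumerate}[label=(\roman*)]
\item the third entry of $a_j$ is the first entry of $a_{j+1}$, for $j<M$;
\item $a_j\in\mathcal A_j$ for all $j$;
\item the first entry of $a_1$ is the function $i\mapsto\{i\}$ on the type of $\sigma_0$, and the tests active on $\sigma_0$ are passed.
\end{enumerate}
At most $(d+1)(3w+1)$ indices are exceptional, and they include all those read by active tests. For the other indices, $\mathcal A_j$ consists of short symbols and, for fixed $\sigma_0$, depends only on whether digit $j$ is present.
\end{lemma}

\begin{proof}
The map $\theta_j$ is injective on the closed simplex $\sigma_{j-1}$. It therefore matches the simplices of $K_j$ inside $\sigma_{j-1}$ with the simplices of $\sd^N\Theta$ inside $\theta_j(\sigma_{j-1})$, respecting faces and carriers. By fullness, the vertex of $\sigma_{j-1}$ of colour $i$ lies in $U_j$ exactly when $\kappa_{j-1}(i)$ meets $\mu_j$. The description of the simplices and of the face relation follows by induction on $j$.

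Consider the closed cube of $D$ which carries $\sigma_0$. At most $d+1$ digits are present in its interior but absent somewhere on its boundary. Its coordinates meet $e_u$ for at most $3(d+1)$ values of $u$. This gives the bound on exceptional indices. If an active test reads digit $j$, then this digit is present and $\sigma_0$ misses $U_j$. Finally, if $j$ is not exceptional, then either digit $j$ is absent and $\mu_j=\emptyset$, or $\mu_j$ is the type of $\sigma_0$. In the latter case the vertex of colour $i$ is on whenever $\kappa(i)$ is a non-empty subset of that type. All values of $\kappa_{j-1}$ have this form, so we may and do discard from $\mathcal A_j$ the symbols for which this fails. The remaining symbols are short.
\end{proof}

\section{Self-reference}\label{sec:self}

In this section we construct a sequence of finite complexes, each of which contains the folded model of the next.

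Let $X$ be a connected recursive simplicial complex of dimension at most $d$, with a base vertex $x_0$. Run its enumeration for $n$ steps, and let $X_n$ be the component of $x_0$ in the subcomplex generated by $x_0$ and the simplices found. The finite complexes $X_n$ exhaust $X$, and $X_n$ can be listed in time polynomial in $n$. Number the simplices in order of appearance. Let $A_n$ be the $(d-1)$-skeleton of $X_n$, and let $B_n$ be $X_n$ with the open $d$-simplices of $X_{n-1}$ removed. Thus
\[
X_{n+1}=X_n\cup_{A_n}B_{n+1}.
\]

A \emph{system of level $n$} is a list of $4^n$ tests on strings of length $2^n$, whose complex $Y_n$ has the following property.
\begin{itemize}
\item[$(*)$] The vertices of colour $i$ which begin with $0$ are the strings consisting of $0$, the $n$-bit number of an $i$-simplex of $B_n$, and then zeros. These vertices span the corresponding copy of $\sd B_n$.
\end{itemize}

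\subsection{Passing down one level}
Suppose that we are given a system of level $n+1$. Let $C_n$ and $C'_n$ now denote the complexes $C$ and $C'$ which Section \ref{sec:tests} builds from it. We shall join $B_n$ to $C'_n$ by a cylinder on $A_n$.

By $(*)$ we have $\sd A_n\subseteq Y_{n+1}$. In the cubical model, map each leg of the star linearly onto the path in $\mathcal T$ from the root to the corresponding leaf. This defines a map $s\colon A_n\to C_n^0$, and $ps$ sends each simplex of $A_n$ into itself. Followed by the map to $D$, it embeds each simplex of $\sd A_n$ as a subcomplex of $D$. So $K_M$ pulls back to a triangulation $\widehat A_n$ of $A_n$. The simplices of $\widehat A_n$ are the pairs $(\sigma,\alpha)$, where $\sigma$ is a simplex of $K_M$, and $\alpha$ is a simplex of $\sd A_n$ whose type is the set of coordinates which are non-zero on $\sigma$.

The map $s$ is simplicial from $\widehat A_n$ to $\sd^{MN+1}C_n$, and is injective on each simplex. Write $s'$ for its composition with the folding. Let $\varphi\colon\widehat A_n\to A_n$ be the simplicial map sending each vertex to the first vertex of its carrier.

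Let $P_n$ be the disjoint union of the face posets of $B_n$, $\widehat A_n$ and $C'_n$, where in addition each $\xi\in\widehat A_n$ is placed above all faces of $\varphi(\xi)$ and of $s'(\xi)$. The \emph{rank} of an element is its dimension, increased by one on $\widehat A_n$. Rank is strictly monotone and takes values in $[d]$, so it colours the order complex $|P_n|$.

\subsection{The fixed point}

\begin{proposition}\label{prop:fixed}
There are $n_0$ and systems of every level $n\ge n_0$ such that $Y_n$ is isomorphic to $|P_n|$, by an isomorphism which is the identity on $\sd B_n$.
\end{proposition}

\begin{proof}
Throughout, $n$ is large. The strings of level $n+1$ have $M=(d+1)2^{n+1}/b$ digits in total.

\emph{Step 1: headers.}
Suppose first that a system of level $n+1$ is given. Assign to $\xi=(\sigma,\alpha)\in\widehat A_n$ the base and word of $s'(\xi)$. For given $\alpha$ and a compatible base, the words which arise are those satisfying (i)--(iii) of Lemma \ref{lem:words} together with:
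\begin{enumerate}
\item[(iv)] if digit $j$ is present, then $v_j$ contains digit $j$ of the tuple of strings $\alpha$.
\end{enumerate}
By $(*)$, only $O(n)$ digits of $\alpha$ are non-zero.

The \emph{core} of an element $\xi\in P_n\smallsetminus B_n$ states whether $\xi$ belongs to $\widehat A_n$ or to $C'_n$, and gives its base and rank. In the first case it also gives $\alpha$ and $\varphi(\xi)$. The base is a chain of at most $d+1$ cubes of $D$, so the core has $O(n)$ bits. The rank and $\varphi(\xi)$ are determined by the rest of the core together with $\kappa_M$.

The core and word determine $\xi$. For $\xi,\xi'\notin B_n$, we have $\xi\le\xi'$ exactly when the bases and words are entrywise so ordered and, if $\xi\in\widehat A_n$, also $\xi'\in\widehat A_n$ and $\alpha\le\alpha'$. Comparisons with elements of $B_n$ depend only on the core.

Call $j$ \emph{special} if it is exceptional, or is $1$ or $M$, or indexes a non-zero digit of $\alpha$. A \emph{record} is an interval in $\{1,\dots,M\}$ together with a set of symbols; it takes $O(n)$ bits. The \emph{header} of $\xi$ is its core followed by a list of records, all in fields of fixed length, whose intervals partition $\{1,\dots,M\}$ in increasing order. Each special $j$ has the record $(\{j\},\{a_j\})$. The remaining indices are divided into maximal intervals on which the digits are all present or all absent. On such an interval the set of symbols allowed by (ii), and by (iv) when it applies, is constant and consists of short symbols. This set is recorded. The present digits form at most $d+1$ intervals, so there are $O(w+n)$ records.

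Call a string of this format a \emph{valid header} if the following hold:
\begin{itemize}
\item the core is well formed, with $\alpha$ compatible with the base;
\item the intervals and the non-special records are those which the core prescribes;
\item the special symbols satisfy (ii), (iii) and, when it applies, (iv);
\item the rank and $\varphi(\xi)$ agree with $\kappa_M$.
\end{itemize}
By Lemma \ref{lem:words}, the elements of $P_n\smallsetminus B_n$ correspond bijectively to pairs consisting of a valid header and a word which satisfies (i) and has each $a_j$ in the set recorded for $j$.

To check validity one needs only $X_n$ and the at most $3(d+1)$ tests $u$ for which $e_u$ meets a coordinate of the cube carrying the base. So if each test of level $n+1$ can be generated from its number in time polynomial in $n$, then valid headers have polynomial length and can be recognised in polynomial time. Here, to generate a test means to output its type, the positions it reads, and a Boolean circuit deciding it.

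\emph{Step 2: tests depending on a machine.}
Let $e$ be the code of an arbitrary deterministic one-tape Turing machine, and put $t=\lfloor2^{n/3}\rfloor$. We lay out a string of length $2^n$ which begins with $1$ as a \emph{table}, a \emph{body}, and padding.

The table is a $t\times t$ array. It is intended to hold the successive configurations of the machine on an input $(e,n,h)$, as in the Cook--Levin theorem, with the halting configuration repeated. Thus the core and each record of $h$ occupy known positions in the first row. The body has $M$ entries. The $j$th is intended to be $a_j$ if this symbol is short, and the dummy value otherwise. In either case $a_j$ can be read from this entry and the record containing $j$. By \eqref{eq:bits} the body takes at most $2^{n-1}$ bits. The table takes $O(|e|t^2)$ bits, so everything fits when $n$ is large in terms of $e$.

For each colour $i$, impose the following tests on $x_i$.
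\begin{enumerate}[label=(\alph*)]
\item If $x_i$ begins with $0$, then the next $n$ bits number an $i$-simplex of $B_n$, and each later bit is zero. We use one test for each later bit.
\item If $x_i$ begins with $1$, then the padding is zero, the table is an accepting computation on an input of the form $(e,n,h)$, and the core of $h$ has rank $i$. We use one test for each padding bit, one for each cell of the table with its neighbours, and one for the initial segment of the first row up to the end of the core.
\item If $x_i$ begins with $1$, then the $j$th entry of the body encodes a symbol from the set recorded for $j$, and $a_j,a_{j+1}$ satisfy (i) if $j<M$. We use one test for each $j$ and each choice of positions for the records involved. It is passed automatically unless the records in these positions contain the relevant indices.
\end{enumerate}
For each pair of colours $i<i'$, impose the following tests on $(x_i,x_{i'})$.
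\begin{enumerate}[label=(\alph*),resume]
\item The two cores, or simplices of $B_n$, are related as Step 1 requires for the first element to lie below the second.
\item If both strings begin with $1$, then their symbols satisfy $a_j\le a'_j$. Again we use one test for each $j$ and each choice of a record position in each string.
\end{enumerate}
There are $O(2^nt^2)$ tests, and we add trivial ones to reach $4^n$.

Given $(e,n,u)$, the $u$th test can be generated in time polynomial in $|e|+n$. This uses only the transition table of $e$, the complex $X_n$, the finite poset of symbols, and arithmetic on numbers with $O(n)$ bits. \emph{It does not refer to any test of level $n+1$.} If $n$ is too small for the layout to fit, we let all tests be trivial. For large $n$, tests (a) and (d) ensure $(*)$, whatever the machine does.

\emph{Step 3: the diagonal argument.}
Let $\mathcal M$ be a machine which, on input $(e,n,h)$, decides whether $h$ is a valid header for the system of level $n+1$ that Step 2 associates to $e$. By Steps 1 and 2 we can take its running time to be polynomial in $|e|+n+|h|$. Now let $e$ be the code of $\mathcal M$.

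Valid headers have length polynomial in $n$, while $t$ grows exponentially. So for large $n$, every valid header has exactly one accepting table, and no other input has one. The strings passing (a)--(c) in colour $i$ therefore correspond bijectively to the elements of $P_n$ of rank $i$. By (d) and (e), a tuple of them is a simplex exactly when the elements form a chain. Hence $Y_n\cong|P_n|$.
\end{proof}

\section{The embedding theorem}\label{sec:embedding}

In this section we prove Theorem \ref{thm:A}. Assume now that $X$ is aspherical, with fundamental group $G$, and take the systems given by Proposition \ref{prop:fixed}.

\subsection{The complexes \texorpdfstring{$Z_n$}{Zn}}
Let $Z_n=X_{n-1}\cup_{A_{n-1}}Y_n$. This is the order complex of the poset defined like $P_n$, but with $X_n$ in place of $B_n$. It is a finite simplicial complex of dimension at most $d$, and it contains $\sd X_n$ as a full subcomplex. So the union $\mathcal N_n$ of the open stars of the vertices of $\sd X_n$ deformation retracts to $X_n$.

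Define $Z_n^\sharp$ in the same way, using the unfolded complex $\sd^{MN+1}C_n$ and the map $s$ in place of $C'_n$ and $s'$. The folding is injective on each simplex of this subdivision, so
\[
Z_n=Z_n^\sharp\cup_{C_n}C'_n ,
\]
and Proposition \ref{prop:folding} applies. The components of $C_n\smallsetminus C_n^+$ are contractible components of $Z_n^\sharp$. Let $Z_n^+$ be the union of the other components.

\begin{lemma}\label{lem:q}
There is a homotopy equivalence $q_n\colon Z_n^+\to Z_{n+1}$ which is the identity on $X_n$, equals $p$ on $C_n^+$, and sends all remaining simplices into $A_n$.
\end{lemma}

\begin{proof}
On $\widehat A_n$, let $q_n$ be the tautological homeomorphism to $A_n$. For a simplex $\xi$ of $\widehat A_n$, the sets $q_n(\xi)$, $\varphi(\xi)$ and $ps(\xi)$ all lie in the carrier of $\xi$ in $A_n$. So we can extend $q_n$ over the remaining simplices by linear interpolation.

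Now $Z_n^+$ is the union of two subcomplexes meeting in $\widehat A_n$, which deformation retract to $X_n$ and to $C_n^+$. The map $q_n$ sends them by homotopy equivalences to $X_n$ and to $Y_{n+1}$, the latter by Lemma \ref{lem:model}. It sends their intersection homeomorphically to $A_n$. As $Z_{n+1}=X_n\cup_{A_n}Y_{n+1}$, the gluing lemma for homotopy equivalences applies.
\end{proof}

Choose a homotopy inverse of $q_n$ relative to $X_n$, and follow it by the folding. This gives a map $f_n\colon Z_{n+1}\to Z_n$ which is the identity on $X_n$. Put $\Gamma_n=\pi_1(Z_n,x_0)$. By Proposition \ref{prop:folding}, $f_n$ identifies $\Gamma_{n+1}$ with a malnormal subgroup of $\Gamma_n$. The maps $X_k\subseteq Z_k\to\dots\to Z_n$, for $k\ge n$, are compatible. They define a map $\iota_n\colon X\to Z_n$ which extends the inclusion of $X_n$ and satisfies $\iota_n=f_n\iota_{n+1}$.

\subsection{Descents}
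Let $E_n$ be the universal cover of a component of $Z_n$. Its sheets which do not lie over $Z_n^+$ are contractible and have trivial stabilisers. If $S$ is any other sheet, then $q_n$ lifts to a homotopy equivalence from $S$ to the universal cover $E_{n+1}$ of a component of $Z_{n+1}$. This identifies the deck group of $E_{n+1}$ with $\Stab(S)$. Composing with $r_S$, we obtain a $\Stab(S)$-equivariant map $E_n\to E_{n+1}$. A \emph{descent} is an infinite sequence $E_k\to E_{k+1}\to\cdots$ of such maps.

\begin{lemma}\label{lem:descent}
Consider a descent and a compact subset of its first term. For all large $n$, the image of this subset in $E_n$ either lies over $\mathcal N_n$, or lies in an open vertex star and misses the preimage of $X_n$.
\end{lemma}

\begin{proof}
There is $\delta>0$, depending only on $d$, such that every ball of radius $\delta$ in $E_n$ lies in the open star of a vertex of the carrier of its centre. In particular, the $\delta$-neighbourhood of the preimage of $X_n$ lies over $\mathcal N_n$.

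A \emph{block} of $E_n$ is a closed simplex or a component of the preimage of $X_n$. We claim that $E_n\to E_{n+1}$ sends each block either into a component of the preimage of $X_{n+1}$, or to a set of diameter at most $\eps_n=O(4^{-n})$.

Indeed, $r_S$ sends a simplex over $C'_n$ into a closed vertex star of $\widehat S$, which covers part of $\sd C_n^+$. By Lemma \ref{lem:model}, the image of this star in $E_{n+1}$ has diameter $O(4^{-n})$. Any other block is the image of a connected subset of a single sheet. If this sheet is not $S$, then the same estimate holds by Proposition \ref{prop:folding}(2). If it is $S$, then Lemma \ref{lem:q} shows that the image lies over $X_n$. This proves the claim.

Let $L_n$ be the least number such that any two points of the image in $E_n$ are joined by a chain of at most $L_n$ blocks, with consecutive blocks meeting. It is finite by compactness. Once $\eps_n<\delta$, any two points in the image of a block are joined by at most two blocks. Hence $L_{n+1}\le2L_n$ for large $n$, and $\eta_n=L_n\eps_n$ tends to zero.

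Take $n$ with $2\eta_n<\delta$. If the image in $E_{n+1}$ lies within distance $2\eta_n$ of the preimage of $X_{n+1}$, then it lies over $\mathcal N_{n+1}$. Otherwise some point $y$ of it is further away. Consider a chain of at most $L_n$ blocks in $E_n$ starting at a point sent to $y$. By induction along the chain, every block in it has image of diameter at most $\eps_n$. So the whole image lies within distance $\eta_n$ of $y$, and the second alternative holds.
\end{proof}

\begin{theorem}\label{thm:embedding}
Let $G$ have a recursive classifying space $X$ of dimension at most $d$, where $d\ge2$. Then $G$ is a malnormal subgroup of a group $H$ with a finite classifying space of dimension at most $d$, in which every element not conjugate into $G$ lies in a malnormal infinite cyclic subgroup.
\end{theorem}

\begin{proof}
Let $H=\Gamma_{n_0}$. The \emph{based descent} is obtained by fixing a lift of $x_0$ and always choosing the sheet through the base point. Its maps $E_n\to E_{n+1}$ preserve base points and are $\Gamma_{n+1}$-equivariant. On the based component of the preimage of $X_n$, they cover the identity of $X_n$.

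\emph{Injectivity.}
Let $\gamma$ be a based loop in $X_k$, with $k\ge n_0$, which is trivial in $H$. It is then trivial in $\Gamma_k$, so it lifts to the boundary of a singular disc in $E_k$. Apply Lemma \ref{lem:descent} to this disc and the based descent. The images contain the base point, so they eventually lie over $\mathcal N_n$. Hence $\gamma$ is trivial in $\mathcal N_n\simeq X_n$. Thus each $\iota_n$ is injective on fundamental groups, and we regard $G$ as a subgroup of every $\Gamma_n$.

\emph{Asphericity.}
Suppose that the universal cover $E_{n_0}$ of a component of $Z_{n_0}$ has a non-zero homology class $z$ of degree at least $2$. By Proposition \ref{prop:folding}, $z$ is a sum of classes $z_S$ coming from the sheets, and $(r_S)_*z=z_S$. Choose $S$ with $z_S\neq0$. This sheet is not contractible, so it lies over $Z_{n_0}^+$. Repeating the argument gives a descent along which $z$ never vanishes.

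Open stars are contractible. So Lemma \ref{lem:descent} shows that for some $n$ the image of $z$ is represented in the preimage of $X_n$. The inclusion of this preimage in $E_n$ factors through the pullback of $E_n$ along $\iota_n$. Since $\iota_n$ is injective on fundamental groups, each component of this pullback is a universal cover of $X$, and so is contractible. This is a contradiction. Hence the component of $x_0$ in $Z_{n_0}$ is a finite classifying space for $H$. In particular, $H$ is torsion-free.

\emph{Malnormality.}
Let $g\in\bigcap_n\Gamma_n$, and join the base point of $E_{n_0}$ to its $g$-translate by a path. Under the based descent, its images again join the base point to its $g$-translate. They eventually lie over $\mathcal N_n$, so $g\in G$. Thus $G=\bigcap_n\Gamma_n$. This is an intersection of malnormal subgroups of $H$, and so is malnormal.

\emph{The other elements.}
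Let $1\neq h\in H$. Starting from $E_{n_0}$, choose an $h$-invariant sheet and pass to the next level for as long as this is possible. The successive deck groups contain $h$, and each is malnormal in the previous one. If the process stops, then Proposition \ref{prop:folding}(3) puts $h$ in an infinite cyclic subgroup which is malnormal in the last deck group, and hence in $H$.

Otherwise we obtain an $h$-equivariant descent. Apply Lemma \ref{lem:descent} to a path from a point to its $h$-translate. Its image cannot lie in an open vertex star, because such a star injects into $Z_n$. So it eventually lies over $\mathcal N_n$. The conjugacy class of $h$ is then represented by the image under $f_{n_0}\cdots f_{n-1}$ of a loop in $X_n$, and $h$ is conjugate into $G$.
\end{proof}

\subsection{Recursive classifying spaces}
The next lemma completes the proof of Theorem \ref{thm:A}.

\begin{lemma}\label{lem:telescope}
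A countable recursively presented group $G$ of finite cohomological dimension has a finite-dimensional recursive classifying space. If $G$ has geometric dimension $k$, then dimension $k+1$ suffices.
\end{lemma}

\begin{proof}
The geometric dimension $k$ is finite by the Eilenberg--Ganea theorem. Enumerate a triangulated presentation complex for $G$. At the same time, attach a simplicial mapping cone along every simplicial map from an iterated barycentric subdivision of $\partial\Delta^j$, with $j\ge3$, to the part built so far. The result is a recursive classifying space $V$. Since $V$ is homotopy equivalent to a $k$-complex, its identity map is homotopic to a map into its $k$-skeleton $V^{(k)}$.

We compute finite connected subcomplexes $V_1\subseteq V_2\subseteq\cdots$, starting from a vertex. Given $V_i$, search for a finite connected $V_{i+1}$ containing $V_i$ and the first $i$ simplices of $V$, together with a simplicial map to $V_{i+1}$ from an iterated barycentric subdivision of $V_i\times[0,1]$. We require this map to send each vertex at the bottom to a vertex of its carrier in $V_i$, and to send the top into $V_{i+1}^{(k)}$. The search terminates, by compactness and simplicial approximation.

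This gives maps $V_i\to V_{i+1}^{(k)}$ which are homotopic in $V_{i+1}$ to the inclusions. The telescope of
\[
V_1\to V_2^{(k)}\to V_2\to V_3^{(k)}\to\cdots
\]
is homotopy equivalent to $V$. It is also homotopy equivalent to the telescope of the maps $V_i^{(k)}\to V_{i+1}^{(k)}$. Simplicial mapping cylinders give a recursive model of the latter, of dimension at most $k+1$.
\end{proof}

\section{AH, weakly AH and \texorpdfstring{$\BS$}{BS}-free groups of type \texorpdfstring{$\F$}{F}}\label{sec:applications}

In this section we deduce the remaining results of the introduction.

\begin{lemma}\label{lem:transfer}
Let $G\le H$ be as in Theorem \ref{thm:A}. Then $H$ is AH, weakly AH, or $\BS$-free if and only if $G$ is.
\end{lemma}

\begin{proof}
The three properties pass to subgroups. For the converse, note that each $x\neq1$ in $H$ lies in a malnormal subgroup $M_x$ which is infinite cyclic or a conjugate of $G$. Since $H$ is torsion-free, a relation $t^{-1}x^mt=x^n$ with $(m,n)\neq(0,0)$ forces $t\in M_x$. In particular, $M_x$ contains the centraliser of $x$. It also contains any Baumslag--Solitar subgroup whose generator $a$ is $x$, and any subgroup $L\rtimes\Z$ with $L$ locally cyclic and $x\in L$. So a failure of any of the three properties in $H$ takes place in some $M_x$, and therefore in $G$.
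\end{proof}

\begin{theorem}[Theorem \ref{thm:B}]\label{thm:subgroups}
Let $\mathcal P$ be one of the properties AH, weakly AH and $\BS$-free. A finitely generated group embeds in a group of type $\F$ with $\mathcal P$ if and only if it has $\mathcal P$, is recursively presented, and has finite cohomological dimension.
\end{theorem}

\begin{proof}
A group of type $\F$ with $\mathcal P$ satisfies the three conditions, and they pass to finitely generated subgroups. The converse is Theorem \ref{thm:A} together with Lemma \ref{lem:transfer}.
\end{proof}

In the examples below we describe classifying spaces by enumerating cells with explicit piecewise linear attaching maps. Simplicial approximation converts these into recursive simplicial complexes of the same dimension and homotopy type.

\p{Adian extensions}
Following \cite{GKL}, an \emph{Adian extension} is a finitely generated torsion-free group with a cyclic normal subgroup whose quotient is an infinite torsion group. We consider the original example \cite{Adian}.

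We use the following facts from \cite[\S\S18, 19, 31 and 32]{Olshanskii}. For large odd $n$, the free Burnside group $B=B(2,n)$ is infinite, and it has a recursive presentation $\langle a,b\mid w^n,\ w\in\mathcal W\rangle$ with these properties. Each $w\in\mathcal W$ has order $n$. Every element of $B$ is conjugate to a power of some $w$. The relation module is the direct sum of the permutation modules $\Z[B/\langle w\rangle]$ generated by the classes of the relators $w^n$.

\begin{lemma}\label{lem:adian}
The group
\[
K=\langle a,b,z\mid [a,z],\ [b,z],\ w^n=z\ \ (w\in\mathcal W)\rangle
\]
is an Adian extension with a recursive $3$-dimensional classifying space.
\end{lemma}

\begin{proof}
Let $R$ be the kernel of $F(a,b)\to B$. The description of the relation module gives a homomorphism $\chi\colon R\to\Z$ which is invariant under conjugation by $F(a,b)$ and satisfies $\chi(w^n)=1$ for all $w$. Hence $K$ is the quotient of $F(a,b)\times\langle z\rangle$ by
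\[
R'=\{rz^{-\chi(r)}:r\in R\}\cong R .
\]
So $z$ has infinite order in $K$, and $K/\langle z\rangle=B$. The preimage of $\langle w\rangle\le B$ is the infinite cyclic group generated by $w$. Every element of $K$ is conjugate into such a preimage, so $K$ is torsion-free.

Take the product of a two-petalled rose with a circle. For each $w$, map a torus to it using the pair $(w,z)$. Along this torus attach the mapping cylinder of the map to a circle given by $w\mapsto1$, $z\mapsto n$. The result is a $3$-complex with fundamental group $K$.

In its universal cover, the preimage of the product is homotopy equivalent to a graph with fundamental group $R'$. The preimage of the torus for $w$ is a family of annuli indexed by $B/\langle w\rangle$, and the mapping cylinder joins each annulus to its own line. So the universal cover is homotopy equivalent to a graph with discs attached along a basis of its first homology. It is therefore acyclic, and hence contractible.
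\end{proof}

\begin{corollary}[Corollary \ref{cor:C}]\label{cor:separate}
Among groups with finite $3$-dimensional classifying spaces, there is a weakly AH group which is not AH, and there is a $\BS$-free group which is not weakly AH.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:embedding} and Lemma \ref{lem:transfer}, it is enough to find such groups with recursive $3$-dimensional classifying spaces. Adian extensions are weakly AH but not AH \cite[Lemma 5.1]{GKL}, so Lemma \ref{lem:adian} provides the first.

The group $\Z[1/6]\rtimes\Z$, where $\Z$ acts by multiplication by $2/3$, is $\BS$-free but not weakly AH \cite[Theorem 6.9]{GKL}. The telescope of degree $6$ maps of the circle is a classifying space for $\Z[1/6]$. Multiplication by $2/3$ is realised by applying the degree $4$ map to every circle and shifting one step along the telescope. The mapping torus is the required $3$-complex.
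\end{proof}

\p{Dimension two}
Finally, we apply the embedding theorem to infinite aspherical presentations.

\begin{corollary}[Corollary \ref{cor:D}]\label{cor:wild}
There is an AH group with a finite $2$-dimensional classifying space which has unsolvable word problem and contains both $\mathbb Q$ and a torsion-free Tarski monster.
\end{corollary}

\begin{proof}
Take a computable sequence $r_1,r_2,\dots$ of words in $F(a,b)$, of increasing length, which satisfies $C'(1/6)$ and contains no proper powers. Let $I\subseteq\mathbb N$ be recursively enumerable but not recursive, and put $G_1=\langle a,b\mid r_i,\ i\in I\rangle$. By small cancellation theory \cite{LS}, this presentation is aspherical, and $r_i=1$ in $G_1$ exactly when $i\in I$. So $G_1$ has unsolvable word problem. A Baumslag--Solitar relation $t^{-1}x^mt=x^n$ with $x\neq1$ in $G_1$ already holds in the group given by a finite subpresentation. That group is torsion-free hyperbolic, so $\langle x,t\rangle$ is cyclic. Hence $G_1$ is $\BS$-free.

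Let $G_2$ be Ol'shanskii's torsion-free Tarski monster, which has a recursive aspherical presentation; see \cite{Olshanskii} and \cite[Section 1]{Sapir}. Its proper subgroups are cyclic, so it is $\BS$-free. The group $\mathbb Q$ is also $\BS$-free, and has a telescope of circles as a classifying space.

Baumslag--Solitar groups are non-cyclic and freely indecomposable. So $G_1*G_2*\mathbb Q$ is a $\BS$-free group with a recursive $2$-dimensional classifying space. By Theorem \ref{thm:embedding} and Lemma \ref{lem:transfer}, it embeds in a $\BS$-free group $H$ with a finite $2$-dimensional classifying space. This group is AH by \cite[Theorem 4.2]{GKL}, and its word problem is unsolvable because it contains the finitely generated group $G_1$.
\end{proof}

\end{document}
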